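\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\Ot}{\mathcal{O}_2}
\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\asy}{\dashrightarrow}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\her}{her}
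\DeclareMathOperator{\inv}{inv}

\begin{document}

\title[Homotopy classification of morphisms]{Homotopy classification of morphisms\\ from nuclear $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the monoid $[[A,B]]$ of homotopy classes of asymptotic morphisms for every separable nuclear $C^*$-algebra $A$ and every separable stable $\Oi$-stable $C^*$-algebra $B$. It is a disjoint union of ideal-related E-theory groups, one for each homomorphism between the semilattices of compact ideals of $A$ and $B$. The same invariant is complete if $B$ is only assumed to be stable and $\JS$-stable. No simplicity, connectivity or UCT assumption is needed, and traces play no role. As applications we classify the separable nuclear stable $\Oi$-stable $C^*$-algebras up to shape equivalence and prove a Whitehead theorem for them. The homotopy category of the $\Ot$-stable ones turns out to be the category of countable semilattices.
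\end{abstract}

\maketitle

\section{Introduction}

Asymptotic morphisms were introduced by Connes and Higson \cite{CH}. After suspension their homotopy classes form the groups $E(A,B)=[[SA,SB\otimes\K]]$, which agree with $KK(A,B)$ for nuclear $A$. The unsuspended sets $[[A,B]]$ carry finer information. By a theorem of Dadarlat \cite{Da}, two separable $C^*$-algebras are isomorphic in the category with these morphisms exactly if they are shape equivalent in the sense of \cite{EK,Bl}.

There are two large classes of separable nuclear $C^*$-algebras for which the unsuspended theory is known to reduce to KK-theory. Phillips \cite{Ph} proved this for simple unital algebras and full asymptotic morphisms with $\Oi$-stable coefficients. Building on \cite{DL}, Dadarlat and Pennig \cite{DP1} proved it for connective algebras and arbitrary coefficients. In \cite{DP2} they observed that a nonempty compact open subset of the primitive spectrum obstructs connectivity. They used this to show that $[[I(G),\K]]\to K^0(I(G))$ is not bijective for the augmentation ideal of the Hantzsche--Wendt group. Gabe \cite{Ga1} then showed that this is the only obstruction to connectivity for exact algebras. Thus it is known \emph{when} suspension loses information. In this paper we determine \emph{what} is lost.

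Call an ideal compact if its primitive spectrum is compact. The compact ideals of $A$ form a semilattice $\LL(A)$ under sums. An asymptotic morphism $\varphi$ from $A$ to $B$ induces a homomorphism $\varphi_*\colon\LL(A)\to\LL(B)$. For any homomorphism $\Phi\colon\LL(A)\to\LL(B)$, let $E_\Phi(A,B)$ be the E-theory group whose cycles and homotopies are required to carry each compact ideal $I$ asymptotically into $\Phi(I)$. It is one of the groups studied by Dadarlat and Meyer \cite{DM}. We obtain a map
\begin{equation}\label{eq:inv}
\inv\colon [[A,B]]\longrightarrow\coprod_{\Phi\in\Hom(\LL(A),\LL(B))}E_\Phi(A,B),
\qquad [[\varphi]]\longmapsto(\varphi_*,[S\varphi]).
\end{equation}
Our main results are the following. Let $A$ be any separable nuclear $C^*$-algebra and let $B$ be separable and stable.
\begin{enumerate}[(i)]
\item If $B$ is $\Ot$-stable, then $[[A,B]]\cong\Hom(\LL(A),\LL(B))$ (Thm.~\ref{thm:O2}).
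\item If $B$ is $\Oi$-stable, then $\inv$ is bijective (Thm.~\ref{thm:Oinf}).
\item If $B$ absorbs the Jiang--Su algebra $\JS$, then $\inv$ is injective (Thm.~\ref{thm:Z}).
\end{enumerate}
In these terms connectivity is the case $\LL(A)=\{0\}$, and the algebras of Phillips have $\LL(A)=\{0,A\}$. Statement (iii) follows from (ii) and a result that holds for all separable $C^*$-algebras: asymptotic morphisms that become homotopic after tensoring with $1_{\Oi}$ already do so after tensoring with $1_\JS$. We do not determine the range of $\inv$ in case (iii).

It follows, for instance, that two unital $*$-homomorphisms from a simple nuclear $C^*$-algebra to a $\JS$-stable $C^*$-algebra are stably homotopic as asymptotic morphisms if and only if they have the same KK-class, whatever they do on traces (Cor.~\ref{cor:simple}). For every amenable group $G$ we obtain a substitute for the failed isomorphism $[[I(G),\K]]\cong K^0(I(G))$ (Cor.~\ref{cor:deformations}).

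We then turn to shape theory. Separable nuclear stable $\Oi$-stable $C^*$-algebras are classified up to shape equivalence by their compact ideals and E-theory (Thm.~\ref{thm:shape}). If the algebras and their compact ideals satisfy the UCT, this gives a Whitehead theorem in terms of projections and K-theory (Cor.~\ref{cor:whitehead}). In the $\Ot$-stable case the functor $\LL$ is an equivalence onto the category of all countable semilattices (Thm.~\ref{thm:semilattices}).

These results are homotopy counterparts of Kirchberg's classification of nuclear $\Oi$-stable algebras \cite{Ki}, see also \cite{Ga2}. That theory uses the whole ideal lattice, which homotopies do not preserve. Homotopies that respect all ideals are studied in \cite{KR}, and rigidity theorems for homotopy equivalences that respect traces are proved in \cite{Sc,CDS}. Bunke \cite{Bu} compares group completions of spaces of approximate representations with E-theory for nuclear quasidiagonal algebras, whereas we are concerned with the monoids themselves. For $A=\C$, statement (i) is essentially due to Pasnicu and R{\o}rdam \cite{PR} and statement (iii) to Jiang \cite{Ji}.

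The main new step is to construct asymptotic morphisms from prescribed norm functions on the primitive spectrum (Lem.~\ref{lem:completion}, \ref{lem:realization}). The chains of ideals used for this were suggested by Gabe's arcs in the ideal lattice \cite{Ga1}. We also use the separation theorem of Kirchberg and R{\o}rdam \cite{KR} and the scaling elements of Blackadar and Cuntz \cite{BC}. The passage from split exactness to Bott periodicity follows the pattern of \cite{DL}. The use of short spectral intervals of an element with Lebesgue distribution was suggested by \cite{TWW}.

\section{Compact ideals and asymptotic morphisms}

\subsection{Definitions and background}
Ideals are closed and two-sided. The algebras denoted by $A,B,C,D$ are always separable. We write $S=C_0(\R)$ and $SA=S\otimes A$, we write $C^+$ for $C$ with a unit adjoined, and we abbreviate completely positive and contractive to cpc. Put
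\[
D_\infty=C_b([0,\infty),D)/C_0([0,\infty),D).
\]
If $N$ is an ideal of $D$, then $N_\infty$ is the kernel of $D_\infty\to(D/N)_\infty$. An \emph{asymptotic morphism} $\varphi\colon A\asy B$ is a $*$-homomorphism $A\to B_\infty$, and $\varphi_t(a)$ denotes a path representing $\varphi(a)$. A homotopy is an asymptotic morphism into $C([0,1],B)$. The sets $[[A,B]]$ of homotopy classes are the morphisms of the \emph{asymptotic homotopy category}, on which the maximal tensor product is a bifunctor. They are abelian monoids if $B$ is stable.

We will use the following results.
\begin{enumerate}[(F1)]
\item For $\mathcal D\in\{\JS,\Ot,\Oi\}$, the map $\id\otimes1\colon\mathcal D\to\mathcal D\otimes\mathcal D$ is homotopic to an isomorphism \cite[Thm.~2.2]{DW}. Hence, if $B$ is $\mathcal D$-stable, then $\id\otimes 1\colon B\to B\otimes\mathcal D$ is a homotopy equivalence, by homotopies that preserve all ideals.
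\item Every separable nuclear $C^*$-algebra embeds into $\Ot$, and $\Ot\otimes\Ot\cong\Ot\otimes\Oi\cong\Ot$ \cite{KP}. Nonzero projections in $\Oi\otimes\K$ are classified up to homotopy by $K_0(\Oi)=\mathbb Z$, and every class occurs \cite{Cu}. In particular, $\Ot$ embeds nonunitally into $\Oi$.
\item Let $A$ be nuclear, let $Q$ be any $C^*$-algebra and let $\mathcal C$ be an operator convex cone of completely positive maps $A\to Q$. A completely positive map $\theta\colon A\to Q$ lies in the point-norm closure of $\mathcal C$ if each $\theta(a)$ lies in the ideal generated by $\{W(a):W\in\mathcal C\}$ \cite[Prop.~4.2]{KR}.
\item If $A$ is nuclear and connective, for example a nuclear subalgebra of a cone, then $[[A,B\otimes\K]]\cong KK(A,B)$ for all $B$ \cite[Thm.~3.1]{DP1}, \cite{DL}.
\item The algebra $\JS$ has strict comparison of positive elements with respect to its trace $\tau$. It contains a positive contraction whose spectral measure is the Lebesgue measure on $[0,1]$ \cite{Ro}.
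\end{enumerate}

Let $\II(A)$ be the set of ideals of $A$, with the weakest topology making all functions $J\mapsto\|a+J\|$ continuous. It is compact and Hausdorff, being the space of $C^*$-seminorms on $A$. The space $\Prim(A)$ carries the Jacobson topology. On it the function $y\mapsto\|a+y\|$ is lower semicontinuous, attains its supremum, and has compact superlevel sets $\{y:\|a+y\|\ge r\}$ for $r>0$.

An ideal $I$ is \emph{compact} if $\Prim(I)$ is compact. Applying functional calculus to a strictly positive element of $I$, we then find a positive contraction $a\in I$ with $\|a+J\|=1$ whenever $I\not\subset J$. We call $a$ a \emph{test element} for $I$. Its existence shows that $\{J:I\subset J\}$ is open and closed in $\II(A)$. The compact ideals form a countable semilattice $\LL(A)$. Here a semilattice has finite joins and a zero, and homomorphisms preserve both. If $C$ is simple and nuclear, we identify the ideals and the primitive spectrum of $D\otimes C$ with those of $D$.

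Let $X=\Hom(\LL(A),\{0,1\})$, a compact semilattice in the product topology. Given a homomorphism $\Phi\colon\LL(A)\to\LL(D)$ and $N\in\II(D)$, define $x_N\in X$ by
\[
x_N(I)=0\iff\Phi(I)\subset N .
\]
The map $N\mapsto x_N$ is continuous on $\II(D)$, and $x_{N\cap N'}=x_N\vee x_{N'}$. For ideals of $A$ this notation refers to $\Phi=\id$. For $x\in X$, let $J_x$ be the ideal of $A$ generated by all $I\in\LL(A)$ with $x(I)=0$. By compactness of the ideals in $\LL(A)$, it is the smallest ideal $J$ with $x_J=x$. In particular $\II(A)\to X$ is onto.

\begin{definition}
Let $\Phi\colon\LL(A)\to\LL(B)$ be a homomorphism and let $C,C'$ be nuclear. A linear map $A\otimes C\to(B\otimes C')_\infty$ is \emph{$\Phi$-equivariant} if it maps $I\otimes C$ into $(\Phi(I)\otimes C')_\infty$ for all $I\in\LL(A)$. We denote by $E_\Phi(A,B)$ the group of $\Phi$-equivariant asymptotic morphisms $SA\asy SB\otimes\K$ modulo $\Phi$-equivariant homotopy.
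\end{definition}

Let $X'$ be the set $X$ with the topology generated by the sets $U_I=\{x:x(I)=1\}$. The maps $y\mapsto x_y$ make $A$ and $B$ into $C^*$-algebras over the second countable space $X'$, with $A(U_I)=I$ and $B(U_I)=\Phi(I)$. For asymptotic morphisms, equivariance passes to finite intersections and to closed sums of ideals. Hence $E_\Phi(A,B)$ is the group $E_0(X';A,B)$ of \cite{DM}. By \cite[Sec.~2]{DM}, equivariant asymptotic morphisms can be composed up to equivariant homotopy. This applies in particular to $\id\otimes\gamma$, for an asymptotic morphism $\gamma$ between nuclear algebras. The usual interchange rule for $\varphi\otimes\id$ and $\id\otimes\gamma$ holds equivariantly, since it is implemented by a reparametrization.

\subsection{The type of an asymptotic morphism}
Fix a free ultrafilter $\omega$ on $\mathbb N$. A \emph{limit point} of $D$ is a sequence $\xi=(t_j,y_j)_j$ with $t_j\to\infty$ and $y_j\in\Prim(D)$. It defines a $C^*$-seminorm
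\[
\|z\|_\xi=\lim_\omega\|z(t_j)+y_j\|
\]
on $D_\infty$. For $\varphi\colon A\asy D$, let $\ker_\xi\varphi$ be the ideal on which $\|\varphi(\cdot)\|_\xi$ vanishes, so that $\|\varphi(a)\|_\xi=\|a+\ker_\xi\varphi\|$. Given $\Phi\colon\LL(A)\to\LL(D)$, put $x(\xi)=\lim_\omega x_{y_j}\in X$.

\begin{lemma}\label{lem:type}
Let $\varphi\colon A\asy D$ and $I\in\LL(A)$. There is a smallest ideal $\varphi_*(I)$ of $D$ with $\varphi(I)\subset\varphi_*(I)_\infty$, and it is compact. The homomorphism $\varphi_*\colon\LL(A)\to\LL(D)$ is homotopy invariant and functorial. Moreover, $\varphi_*=\Phi$ if and only if $x_{\ker_\xi\varphi}=x(\xi)$ for all limit points $\xi$ of $D$.
\end{lemma}

\begin{proof}
Let $a$ be a test element for $I$. Then $\|\varphi(a)\|_\xi\in\{0,1\}$ for all $\xi$, so the distance of $\|\varphi_t(a)+y\|$ from $\{0,1\}$ tends to $0$ uniformly in $y$. For large $t$ the set $U=\{y:\|\varphi_t(a)+y\|>1/2\}$ is therefore open and compact, and by continuity it does not depend on $t$. Thus $\|\varphi_t(a)+y\|$ converges uniformly to the characteristic function of $U$. Since $a$ generates $I$, we have $\varphi(I)\subset N_\infty$ if and only if $U\subset\Prim(N)$. This proves the first assertion, the additivity of $\varphi_*$, and the last assertion.

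For a homotopy, the same continuity argument shows that $U$ does not depend on the homotopy parameter. Finally, after applying functional calculus to $a$, we may assume that $\varphi_t(a)$ is a test element for $\varphi_*(I)$ for all large $t$. If $\psi\colon D\asy B$ and $r(t)$ grows fast enough, then the norm function of $\psi_{r(t)}(\varphi_t(a))$ tends to the characteristic function of $\Prim(\psi_*\varphi_*(I))$. Hence $(\psi\circ\varphi)_*=\psi_*\varphi_*$.
\end{proof}

We call $\varphi_*$ the \emph{type} of $\varphi$. Asymptotic morphisms of type $\Phi$, and all homotopies between them, are $\Phi$-equivariant. Hence the map \eqref{eq:inv} is well defined. It respects sums and composition.

\subsection{Domination}
For completely positive maps $\theta,\sigma\colon A\to D_\infty$ we write $\theta\preceq\sigma$ if $\|\sigma(a)\|_\xi=0$ implies $\|\theta(a)\|_\xi=0$, for all $a\ge0$ and all limit points $\xi$. We regard $M(D)$ as $M(D)\otimes1\subset M(D\otimes\Oi)$. It commutes with the canonical isometries $s_1,s_2,\dots\in1\otimes\Oi$.

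\begin{lemma}\label{lem:domination}
Let $A$ be nuclear and let $\pi\colon A\to M(D)_\infty$ be a $*$-homomorphism. Let $h,k\in M(D)_\infty$ be positive contractions such that $kh=h$, $h$ commutes with $\pi(A)$, and $h\pi(A)\subset D_\infty$. Let $\theta\colon A\to D_\infty$ be completely positive, with $\theta\preceq h\pi$ and $\theta(a)\le k$ for all positive contractions $a$. Then there is $v\in(D\otimes\Oi)_\infty$ such that
\[
v^*\pi(a)v=\theta(a)\quad(a\in A),\qquad v^*v\le k,\qquad kv=v .
\]
\end{lemma}

\begin{proof}
Put $Q=(D\otimes\Oi)_\infty$. We first show that $\theta(a)$ lies in the ideal of $Q$ generated by $h\pi(a)$. By the Schwarz inequality we may assume $a\ge0$. Let $z(t)$ and $w(t)$ be positive paths representing $\theta(a)$ and $h\pi(a)$, and let $\ep>0$. Since $\theta\preceq h\pi$, there is $\delta>0$ such that, for large $t$ and all $y$, the inequality $\|w(t)+y\|\le\delta$ implies $\|z(t)+y\|\le\ep$. So $(z(t)-\ep)_+$ lies in the ideal generated by $(w(t)-\delta)_+$. It is thus within $\ep$ of a finite sum $\sum d_j^*d_j$ with $d_j\in(w(t)-\delta)_+^{1/2}D$. Let $g$ be continuous with $g(0)=0$ and $g=1$ on $[\delta,\infty)$. Then $d=\sum s_jd_j$ satisfies
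\[
\|d\|^2\le\|z(t)\|+\ep,\qquad\|d^*g(w(t))d-z(t)\|<3\ep .
\]
The second estimate persists in a neighborhood of $t$. Gluing such elements $d^{(m)}$ to $\sum_m\lambda_m(t)^{1/2}s_md^{(m)}$ with a partition of unity $(\lambda_m)$, we obtain a bounded continuous path that satisfies this estimate for all large $t$. This proves the claim.

The maps $a\mapsto\sum_jq_j^*h\pi(a)q_j$ with $q_j\in Q$ form an operator convex cone. By (F3), $\theta$ lies in its closure. Consider elements $\sum_js_j\pi(e)h^{1/2}q_j$, where $e$ belongs to an approximate unit of $A$, and recall that $\theta(e^2)\le k$. We obtain $v_n\in Q$ with
\[
kv_n=v_n,\qquad v_n^*v_n\le k+1/n,\qquad\|v_n^*\pi(a)v_n-\theta(a)\|<1/n
\]
for the first $n$ terms $a$ of a dense sequence in $A$. Choose representing paths, and choose $t_n\nearrow\infty$ such that these relations hold up to $2/n$ for $t\ge t_n$. Let $(\lambda_n)$ be a partition of unity on $[t_2,\infty)$ with $\lambda_n$ supported in $[t_n,t_{n+2}]$. Then $v(t)=\sum_n\lambda_n(t)^{1/2}s_nv_n(t)$ has the required properties.
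\end{proof}

If $\varphi\colon A\asy D$ and $v\in D_\infty$ satisfies $v^*v\varphi=\varphi$, then $v\varphi v^*$ is an asymptotic morphism which is stably homotopic to $\varphi$. A homotopy is given by conjugation with the columns $(\cos s,\,v\sin s)^T$, $0\le s\le\pi/2$.

\begin{corollary}\label{cor:kernels}
Let $A$ be nuclear and let $\varphi,\psi\colon A\asy D$ satisfy $\ker_\xi\varphi=\ker_\xi\psi$ for all $\xi$. Then $[[\varphi\otimes1]]=[[\psi\otimes1]]$ in $[[A,D\otimes\Ot\otimes\K]]$.
\end{corollary}

\begin{proof}
Embed $\Oi$ unitally into $\Ot$ and omit $\otimes1$ from the notation. Lemma~\ref{lem:domination} with $h=k=1$ gives a contraction $v$ with $v^*\psi v=\varphi$. Writing $|z|^2=z^*z$, we have
\[
|\psi(a)v-v\varphi(a)|^2=\varphi(a)^*(v^*v-1)\varphi(a)\le0 .
\]
Hence $\psi v=v\varphi$ and $v^*v\varphi=\varphi$. It follows that $\psi$ is the orthogonal sum of the $*$-homomorphisms $v\varphi v^*$ and $\rho=\psi-v\varphi v^*$, so $[[\psi]]=[[\varphi]]+[[\rho]]$. Since $1\oplus1\sim1$ over $\Ot$, the class $[[\varphi]]$ is idempotent. Thus $[[\psi]]=[[\psi]]+[[\varphi]]$, and the result follows by symmetry.
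\end{proof}

\section{Homotopy classification of asymptotic morphisms}

\subsection{$\Ot$-stable coefficients}
In this subsection $A$ is nuclear, and $(a_i)_{i\ge1}$ is a dense sequence in its set of positive contractions. In view of Corollary~\ref{cor:kernels}, what matters about an asymptotic morphism are the functions $\|\varphi_t(a_i)+y\|$. We first construct suitable functions and then show that they come from an asymptotic morphism.

Fix a \emph{level} $n\ge1$ and put $\ep=1/n$. We equip $\R^n$ with the maximum norm and the coordinatewise order. Strict inequalities are meant in every coordinate. Let
\[
\nu(J)=(\|a_1+J\|,\dots,\|a_n+J\|),\qquad\Omega_n=\nu(\II(A))\subset[0,1]^n .
\]
The set $\Omega_n$ is compact, and $\nu(J\cap J')=\nu(J)\vee\nu(J')$. Call two points of $\Omega_n$ equivalent if they are joined by an \emph{$\ep$-chain}, that is, a finite sequence in $\Omega_n$ with consecutive distances less than $\ep$. There are finitely many classes, and they are compact. Since $\|u\vee w-u'\vee w\|\le\|u-u'\|$, the set $\Gamma$ of classes is a quotient semilattice of $\Omega_n$. Each $c\in\Gamma$ is closed under $\vee$, so it has a largest element $m_c$, and $c\le c'$ implies $m_c\le m_{c'}$. Let $O_c$ be the open $\ep$-neighborhood of $c$ in $\R^n$. Then
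\begin{equation}\label{eq:joins}
O_c\vee O_{c'}\subset O_{c\vee c'} .
\end{equation}

\begin{lemma}\label{lem:chains}
The class of $\nu(J)$ depends only on $x_J$. The resulting map $X\to\Gamma$, $x\mapsto c(x)$, is a continuous homomorphism.
\end{lemma}

\begin{proof}
Put $J_0=J$, and let $J_{j+1}\subset J_j$ be the ideal generated by the elements $(a_i-\|a_i+J_j\|-\ep/2)_+$, $i\le n$. Then $\nu(J_j)\le\nu(J_{j+1})\le\nu(J_j)+\ep/2$, so all $\nu(J_j)$ lie in one class. As the sequence is increasing and bounded, we have $\nu(J_{j+1})\le\nu(J_j)+\ep/4$ for some $j$. The elements $d_i=(a_i-\|a_i+J_j\|-\ep/4)_+$ then belong to $J_{j+1}$, and the elements $(d_i-\ep/4)_+$ generate it. Hence
\[
\Prim(J_{j+1})=\bigcup_{i\le n}\{y:\|d_i+y\|\ge\ep/4\}
\]
is compact. With $x=x_J$ we obtain $J_{j+1}\subset J_x\subset J$ and $\nu(J)\le\nu(J_x)\le\nu(J_{j+1})$. Since $\Omega_n\to\Gamma$ preserves the order, $\nu(J)$ and $\nu(J_x)$ have the same class. The last assertion holds because $\II(A)\to X$ is a continuous surjection of compact Hausdorff spaces which turns intersections into joins.
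\end{proof}

Now fix a homomorphism $\Phi\colon\LL(A)\to\LL(D)$ and write $c(N)=c(x_N)$ for $N\in\II(D)$. An intersection of ideals is the limit in $\II(D)$ of its finite subintersections. Therefore
\begin{equation}\label{eq:intersections}
c\Bigl(\bigcap_\lambda N_\lambda\Bigr)=\bigvee_\lambda c(N_\lambda).
\end{equation}
In particular, $\{y\in\Prim(D):c(y)\le c\}$ is closed for each $c\in\Gamma$. As $\Gamma$ is finite, $\{y\in\Prim(D):c(y)\ge c\}$ is open.

A \emph{tuple over $D$} is an $n$-tuple $b=(b_1,\dots,b_n)$ of positive matrices over $D$. Let $b(N)\in\R^n$ be the vector of their norms modulo $N$. Note that $(b\oplus r)(N)=b(N)\vee r(N)$. We say that $b$ is
\begin{itemize}
\item \emph{admissible at $N$} if $b(N)\in O_{c(N)}$,
\item \emph{admissible} if it is admissible at all $y\in\Prim(D)$,
\item \emph{subadmissible} if $b(y)<m_{c(y)}+\ep$ for all $y\in\Prim(D)$.
\end{itemize}
Admissible tuples are subadmissible. Dropping the last entry of an admissible tuple of level $n+1$ gives an admissible tuple of level $n$. If $b$ is admissible at all primitive ideals containing $N$, then it is admissible at $N$. This follows from \eqref{eq:joins} and \eqref{eq:intersections}, since norms are attained at primitive ideals. For $N=D$ it holds because $b(D)=0=\nu(A)$.

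\begin{lemma}\label{lem:completion}
Let $D_0$ be an ideal of $D$. Let $b$ be a subadmissible tuple over $D$ which is admissible at all primitive ideals containing $D_0$. Then there is a tuple $r$ over $D_0$ such that $b\oplus r$ is admissible.
\end{lemma}

\begin{proof}
Extend the order of $\Gamma$ to a total order. Arguing by induction, let $c\in\Gamma$ and suppose that $b$ is also admissible at all primitive $y$ for which $c(y)$ precedes $c$. Let $H$ be the ideal with
\[
\Prim(H)=\{y\in\Prim(D_0):c(y)\ge c\}.
\]
It suffices to find a tuple $r$ over $H$, with $r(y)\le m_c$ for all $y$, such that $b\oplus r$ is admissible at all primitive $y$ with $c(y)=c$. Indeed, $b\oplus r$ is then subadmissible, and nothing has changed at the primitive ideals treated earlier or containing $D_0$.

Suppose that $N\supset H$ and $c(N)=c$. Every primitive $y\supset N$ contains $D_0$ or has $c(y)<c$, so $b$ is admissible at $N$. Thus no member of the compact set $\{N\in\II(D):c(N)=c,\ b(N)\notin O_c\}$ contains $H$. Choose $h\in H_+$ with $\|h+N\|>3$ on this set. The set
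\[
Y=\{y\in\Prim(D):c(y)\le c,\ 1\le\|h+y\|\le3\}
\]
is closed in a compact set, hence compact. Each $y\in Y$ lies in $\Prim(H)$, so $c(y)=c$ and $b(y)\in O_c$. Hence $Y$ is covered by the open sets
\[
W_u=\{y\in\Prim(H):b(y)>u-\ep\},\qquad u\in c .
\]
Choose finitely many $u_j\in c$, and positive contractions $f_j$ in the ideals corresponding to $W_{u_j}$, such that $\max_j\|f_j+y\|=1$ for all $y\in Y$.

Taking successive joins along an $\ep$-chain from $u_j$ to $m_c$, we obtain an increasing $\ep$-chain with the same ends. So there is an increasing continuous path $\gamma_j\colon[0,1]\to[0,1]^n$ that runs linearly from $0$ to $u_j$, and then inside $O_c$ from $u_j$ to $m_c$. Applying its coordinate functions to $f_j$ gives a tuple $\gamma_j(f_j)$ over $H$, whose value at $y$ is $\gamma_j(\|f_j+y\|)$. Let $g$ be an increasing continuous function with $g=0$ on $[0,1]$ and $g=1$ on $[3,\infty)$. Put
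\[
r=g(h)\,m_c\oplus\bigoplus_j\gamma_j(f_j).
\]
Clearly $r(y)\le m_c$ for all $y$.

Let $c(y)=c$. If $\|h+y\|\ge1$, then $r(y)=m_c$, and $b(y)\vee m_c\in O_c$ by subadmissibility. Suppose that $\|h+y\|<1$. Then $g(h)\in y$, and $\|b(y)-u\|<\ep$ for some $u\in c$. By \eqref{eq:joins} it is enough to show that $b(y)\vee w\in O_c$ for each $w=\gamma_j(\|f_j+y\|)$. This is clear if $w=0$ or $w\in O_c$. Otherwise $w\le u_j$ and $y\in W_{u_j}$, so that
\[
(u\vee u_j)-\ep<b(y)\le b(y)\vee w<(u\vee u_j)+\ep .
\]
Since $u\vee u_j\in c$, the proof is complete.
\end{proof}

We now let the level vary.

\begin{lemma}\label{lem:realization}
Let $b_i\in C_b([0,\infty),D\otimes\K)$, $i\ge1$, be positive and let $0<t_0<t_1<\dots$ tend to infinity. Suppose that $(\|b_i(t)+y\|)_{i\le n}$ has distance less than $1/n$ from $\Omega_n$, for all $n\ge1$, $t\in[t_n,t_{n+1}]$ and $y\in\Prim(D)$. Then there is $\sigma\colon A\asy D\otimes\Ot\otimes\K$ with $\|\sigma(a_i)\|_\xi=\|b_i\|_\xi$ for all $i$ and all limit points $\xi$.
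\end{lemma}

\begin{proof}
For each $\xi$ and $n$ the vector $(\|b_i\|_\xi)_{i\le n}$ lies in $\Omega_n$. By compactness of $\II(A)$ there is an ideal $J_\xi$ with $\|b_i\|_\xi=\|a_i+J_\xi\|$ for all $i$. We must construct $\sigma$ with $\ker_\xi\sigma=J_\xi$.

Put $\beta_i(t,y)=\|b_i(t)+y\|$ on $[0,\infty)\times\Prim(D)$, which is the primitive spectrum of $C_0([0,\infty),D)$. For each $n$ choose a finite set $\mathcal J_n\subset\II(A)$ whose image is $1/n$-dense in $\Omega_n$. For $J\in\mathcal J_n$ consider the open set
\[
W_{n,J}=\{(t,y):t_{n-1}<t<t_{n+2},\ \ \beta_i(t,y)>\|a_i+J\|-2/n\ \text{ for all } i\le n\}.
\]
For $i\le n$ and $1\le j\le n$, the compact set $\{(t,y):t_n\le t\le t_{n+1},\ \beta_i(t,y)\ge j/n\}$ is covered by those $W_{n,J}$ for which $\|a_i+J\|>(j-2)/n$. Apply functional calculus to a strictly positive element of the ideal corresponding to $W_{n,J}$. This gives positive contractions $h_{n,J},k_{n,J}$ in that ideal, with $k_{n,J}h_{n,J}=h_{n,J}$, such that these finitely many coverings persist when $W_{n,J}$ is replaced by the set where $h_{n,J}$ has norm one. For $t\in[t_n,t_{n+1}]$, $y\in\Prim(D)$ and $i<n$ we obtain
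\begin{align*}
\beta_i(t,y)-\tfrac3n&\le\max_{m,J}\|h_{m,J}(t)+y\|\,\|a_i+J\|\\
&\le\max_{m,J}\|k_{m,J}(t)+y\|\,\|a_i+J\|\le\beta_i(t,y)+\tfrac2{n-1}.
\end{align*}

By (F2) there are $*$-homomorphisms $\iota_J\colon A\to\Ot$ with kernel $J$. Let $D'=D\otimes\Ot\otimes\K$ and form the diagonal sums
\[
\pi(a)=\bigoplus_{m,J}1\otimes\iota_J(a)\in M(D'),\qquad
h=\bigoplus_{m,J}h_{m,J}\otimes1,\qquad k=\bigoplus_{m,J}k_{m,J}\otimes1 .
\]
The last two sums are locally finite in $t$. They define elements of $D'_\infty$ which commute with $\pi(A)$ and satisfy $kh=h$. By the estimates above and the density of $(a_i)$,
\begin{equation}\label{eq:hk}
\|h\pi(a)\|_\xi=\|k\pi(a)\|_\xi=\|a+J_\xi\|\qquad(a\ge0).
\end{equation}
Thus Lemma~\ref{lem:domination} applies to $\theta=k\pi$. It gives $v\in Q=(D'\otimes\Oi)_\infty$ with $v^*\pi v=k\pi$, $v^*v\le k$ and $kv=v$. From
\[
|\pi(a)v-v\pi(a)|^2=\pi(a)^*(v^*v-k)\pi(a)\le0
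\]
we see that $v$ commutes with $\pi(A)$ and that $(k-v^*v)\pi(A)=0$.

Let $F$ be the quotient of $Q\cap\pi(A)'$ by the annihilator of $\pi(A)$. Products $z\pi(a)\in Q$ are well defined for $z\in F$. In $F$ the elements $v_j=s_jv$ satisfy $v_i^*v_j=\delta_{ij}k$ and $kv_j=v_j$. As in \cite{BC}, the element $w=v_1+(1-k)^{1/2}\in F^+$ is an isometry. The projection $p=1-ww^*$ lies in the ideal of $F$ generated by $k$, because $w=1$ modulo this ideal. Also $pv_2=v_2$, because $w^*v_2=0$. Define a $*$-homomorphism $\sigma\colon A\to Q$ by $\sigma(a)=p\pi(a)$. Then $\sigma(a)$ lies in the ideal generated by $k\pi(a)$, and $v_2^*\sigma(a)v_2=k\pi(a)$. By \eqref{eq:hk} we have $\ker_\xi\sigma=J_\xi$. It remains to identify $\Ot\otimes\Oi$ with $\Ot$.
\end{proof}

The next proposition yields both existence and uniqueness, and it will be used again for $\Oi$.

\begin{proposition}\label{prop:main}
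Let $\Phi\colon\LL(A)\to\LL(D)$ be a homomorphism and let $D_0$ be an ideal of $D$. Let $\theta\colon A\to D_\infty$ be a $\Phi$-equivariant cpc map which induces an asymptotic morphism $A\asy D/D_0$ of type $I\mapsto(\Phi(I)+D_0)/D_0$. Then there is $\sigma\colon A\asy D\otimes\Ot\otimes\K$ of type $\Phi$ such that
\[
\|\theta(a)\|_\xi\le\|\sigma(a)\|_\xi\qquad(a\ge0)
\]
for all limit points $\xi$ of $D$, with equality for the limit points of $D/D_0$.
\end{proposition}

\begin{proof}
Represent $\theta(a_i)$ by positive paths $\theta_i(t)$, and fix a level $n$. Let $\xi=(t_j,y_j)_j$ be a limit point and put $x=x(\xi)$. Then $c(y_j)=c(x)$ for $\omega$-almost all $j$. By equivariance $\|\theta(\cdot)\|_\xi$ vanishes on $J_x$, so
\[
(\|\theta(a_i)\|_\xi)_{i\le n}\le\nu(J_x)\le m_{c(x)} .
\]
If all $y_j$ contain $D_0$, then the vector on the left lies in the class $c(x)$, by Lemmas~\ref{lem:type} and~\ref{lem:chains}. Since $\xi$ was arbitrary, the tuple $(\theta_i(t))_{i\le n}$ satisfies the hypotheses of Lemma~\ref{lem:completion} for all large $t$, say for $t\ge t_n$. We may assume that $t_n\nearrow\infty$.

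For each $n$ choose a tuple $(r_i(t_n))_{i\le n}$ over $D_0$ such that $(\theta_i(t_n)\oplus r_i(t_n))_{i\le n}$ is admissible at level $n$. For $i\le n$ interpolate linearly between $r_i(t_n)$ and $r_i(t_{n+1})$. Then $(\theta_i\oplus r_i)_{i\le n}$ is a subadmissible tuple over $C([t_n,t_{n+1}],D)$, with respect to $I\mapsto C([t_n,t_{n+1}],\Phi(I))$. It is admissible at the primitive ideals containing $C_0((t_n,t_{n+1}),D_0)$. By Lemma~\ref{lem:completion} it becomes admissible after we add a tuple over this ideal as a direct summand. The added tuple vanishes at both ends of the interval.

Putting the intervals together, we obtain bounded continuous paths $b_i$ for $t\ge t_i$, which we extend constantly to the left. Each $b_i$ is the direct sum of $\theta_i$ and a path in $D_0\otimes\K$, and $(b_i(t))_{i\le n}$ is admissible at level $n$ for $t\ge t_n$. Lemma~\ref{lem:realization} gives $\sigma$ with the required norms.

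To find the type of $\sigma$, let $J=\ker_\xi\sigma$ and $I\in\LL(A)$. Choose $a_i$ within $1/4$ of a test element for $I$, and a level $n\ge\max\{i,3\}$. The $i$-th coordinate of $\nu(J')$ is at most $1/4$ if $I\subset J'$, and at least $3/4$ otherwise. This alternative cannot change in a step of length at most $1/n$. By admissibility, $\nu(J)$ has distance at most $1/n$ from the class of $\nu(J_{x(\xi)})$. Hence $x_J(I)=x(\xi)(I)$, and $\sigma_*=\Phi$ by Lemma~\ref{lem:type}.
\end{proof}

\begin{theorem}\label{thm:O2}
Let $A$ and $B$ be separable $C^*$-algebras with $A$ nuclear. Every homomorphism $\LL(A)\to\LL(B)$ is the type of an asymptotic morphism $A\asy B\otimes\Ot\otimes\K$. If $\varphi,\psi\colon A\asy B$ have the same type, then $\varphi\otimes1_{\Ot}$ and $\psi\otimes1_{\Ot}$ are stably homotopic. In particular, if $B$ is stable and $\Ot$-stable, then
\[
[[A,B]]\cong\Hom(\LL(A),\LL(B)).
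\]
\end{theorem}

\begin{proof}
For existence, apply Proposition~\ref{prop:main} with $D_0=D=B$ and $\theta=0$. For uniqueness, apply it with $D=C([0,1],B)$, $D_0=C_0((0,1),B)$ and $\theta=(1-s)\varphi+s\psi$. We obtain a homotopy whose ends $\sigma_0$ and $\sigma_1$ have the same ideals $\ker_\xi$ as $\varphi$ and $\psi$, respectively. By Corollary~\ref{cor:kernels},
\[
[[\varphi\otimes1\otimes1]]=[[\sigma_0\otimes1]]=[[\sigma_1\otimes1]]=[[\psi\otimes1\otimes1]]
\]
in $[[A,B\otimes\Ot\otimes\Ot\otimes\K]]$. Now use $\Ot\otimes\Ot\cong\Ot$. The last assertion follows from (F1).
\end{proof}

\subsection{$\Oi$-stable coefficients}
In this subsection $A$ is nuclear, $B$ is stable and $\Oi$-stable, and $\Phi\colon\LL(A)\to\LL(B)$ is a fixed homomorphism. For nuclear $C$ let $\mathcal M(C)$ be the monoid of $\Phi$-equivariant asymptotic morphisms $A\otimes C\asy B$ modulo equivariant homotopy. It is a contravariant functor with respect to asymptotic morphisms in $C$. By (F1) it does not change if we compose with
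\[
j\colon B\to B\otimes\Oi\otimes\K,\qquad j(b)=b\otimes1\otimes e_{11}.
\]
The monoid $\mathcal M(\C)$ consists of the classes in $[[A,B]]$ of type at most $\Phi$. Let $G_\Phi$ be the set of classes of type exactly $\Phi$. Since types add, $G_\Phi+\mathcal M(\C)\subset G_\Phi$.

\begin{lemma}\label{lem:group}
$G_\Phi$ is an abelian group.
\end{lemma}

\begin{proof}
It is nonempty by Theorem~\ref{thm:O2}, since $\Ot$ embeds into $\Oi$. Let $q\in\Oi$ be the unit of a copy of $\Ot$, so that $[q]=0$. Let $p\in\Oi$ be a projection with $[p]=-1$. For $\varphi$ of type $\Phi$, (F2) gives
\[
[[\varphi\otimes1]]+[[\varphi\otimes q]]=[[\varphi\otimes1]],\qquad
[[\varphi\otimes1]]+[[\varphi\otimes p]]=[[\varphi\otimes q]].
\]
By Theorem~\ref{thm:O2}, the class $[[\varphi\otimes q]]$ does not depend on $\varphi$. It is therefore a neutral element, and $[[\varphi\otimes p]]$ is an inverse of $[[\varphi\otimes 1]]$.
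\end{proof}

The next lemma is a form of split exactness. Let $\epsilon\colon C^+\to\C$ be the canonical character.

\begin{lemma}\label{lem:split}
The restriction map $\mathcal M(C^+)\to\mathcal M(C)$ is onto. If $u,u'\in\mathcal M(C^+)$ have the same restriction, then $u+\epsilon^*\eta=u'+\epsilon^*\eta'$ for some $\eta,\eta'\in\mathcal M(\C)$.
\end{lemma}

\begin{proof}
Let $D$ be $B$ or $C([0,1],B)$, and let $\kappa\colon A\otimes C\asy D$ be equivariant. We claim that $j\circ\kappa$ extends to an equivariant asymptotic morphism on $A\otimes C^+$.

By the Choi--Effros theorem we can represent $\kappa$ by cpc maps $\kappa_t$. Put $\theta_t(a)=\kappa_t(a\otimes f_t)$, where $(f_t)$ is a continuous approximate unit of $C$. If $(f_t)$ moves slowly enough, then $\theta$ is equivariant and
\[
\theta(a)\kappa(z)=\kappa(az)\qquad(a\in A,\ z\in A\otimes C).
\]
Indeed, only countably many conditions have to be met. By Proposition~\ref{prop:main} with $D_0=D$, and the embedding $\Ot\subset\Oi$, there is $\sigma\colon A\asy D\otimes\Oi\otimes\K$ of type $\Phi$ with $j\theta\preceq\sigma$. We omit $j$ from the notation. After tensoring with another copy of $\Oi$, Lemma~\ref{lem:domination} gives a contraction $v$ with $v^*\sigma v=\theta$. Then
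\[
|\sigma(a)v\kappa(z)-v\kappa(az)|^2=\kappa(az)^*(v^*v-1)\kappa(az)\le0 .
\]
Hence $v^*v\kappa=\kappa$ and $\sigma(a)v\kappa(z)=v\kappa(az)$. It follows that
\[
\tilde\kappa(z+a\otimes1)=v\kappa(z)v^*+\sigma(a)
\]
is an equivariant asymptotic morphism on $A\otimes C^+$. Let $U$ be the standard $2\times2$ unitary dilation of $v$, with first column $(v,(1-v^*v)^{1/2})^T$. Then $U^*(\tilde\kappa\oplus0)U$ extends $\kappa\oplus0$. Absorbing the additional factors $\Oi$ and $M_2$ proves the claim.

The case $D=B$ gives surjectivity. The case $D=C([0,1],B)$ reduces the second assertion to the situation where $u$ and $u'$ extend the same asymptotic morphism $\kappa$. Let $\sigma$ and $\sigma'$ be their restrictions to $A\otimes1$. The range of $\kappa$ is an ideal in the $C^*$-algebra generated by the ranges of $u$ and $u'$, and it annihilates $\sigma(a)-\sigma'(a)$. Running slowly through a continuous quasicentral approximate unit of this ideal, we obtain a positive contraction $h\in B_\infty$ that commutes with $\sigma(A)$ and $\sigma'(A)$, such that $h\kappa=\kappa$ and $h\sigma=h\sigma'$. Conjugation by the unitary
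\[
\begin{pmatrix}h^{1/2}&-(1-h)^{1/2}\\(1-h)^{1/2}&h^{1/2}\end{pmatrix}
\]
fixes $\kappa\oplus0$ and carries $\sigma\oplus\sigma'$ to $\sigma'\oplus\sigma$. Thus $u+\epsilon^*[[\sigma']]=u'+\epsilon^*[[\sigma]]$.
\end{proof}

\begin{theorem}\label{thm:Oinf}
Let $A$ be a separable nuclear $C^*$-algebra and let $B$ be separable, stable and $\Oi$-stable. For every homomorphism $\Phi\colon\LL(A)\to\LL(B)$, suspension is a group isomorphism $G_\Phi\to E_\Phi(A,B)$. Consequently
\[
\inv\colon[[A,B]]\longrightarrow\coprod_\Phi E_\Phi(A,B)
\]
is bijective.
\end{theorem}

\begin{proof}
Let $e$ be the neutral element of $G_\Phi$. Given $u\in\mathcal M(C^+)$ and a projection $p$ in a matrix algebra over $C^+$, let $p^*u\in\mathcal M(\C)$ be the class of $a\mapsto u(a\otimes p)$. The map $p\mapsto p^*u+e$ induces a homomorphism $K_0(C^+)\to G_\Phi$. It depends additively on $u$, and it vanishes on $K_0(C)$ if $u=\epsilon^*\eta$. By Lemma~\ref{lem:split} we obtain a well defined pairing
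\[
\langle\cdot,\cdot\rangle\colon\mathcal M(C)\times K_0(C)\to G_\Phi .
\]
It has the following properties.
\begin{enumerate}[(a)]
\item $\langle\gamma^*\kappa,\beta\rangle=\langle\kappa,\gamma_*\beta\rangle$ for $\gamma\colon C'\asy C$ and $\beta\in K_0(C')$.
\item $\langle\varphi\otimes\id_\K,[e_{11}]\rangle=[[\varphi]]$ for $\varphi$ of type $\Phi$.
\item $[S\langle\kappa,\beta\rangle]=[S\kappa]\circ(\id_A\otimes\beta)$ in $E_\Phi(A,B)$, where we identify $K_0(C)$ with $E(\C,C)=[[S,SC\otimes\K]]$.
\end{enumerate}
For (a) one passes to the unitization of $\gamma$, and (b) holds by definition. Property (c) follows by additivity from the corresponding identity for projections over $C^+$, since the idempotent $e$ suspends to $0$.

Let $\alpha\colon S^2\asy\K$ be the inverse Bott morphism \cite{CH}, where $S^2=S\otimes S$. Let $\beta\in K_0(S^2)$ be the generator with $\alpha_*\beta=[e_{11}]$. For $\varphi$ of type $\Phi$, properties (a) and (b) give
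\[
[[\varphi]]=\langle\alpha^*(\varphi\otimes\id_\K),\beta\rangle=\langle(\alpha\otimes\id_B)\circ S^2\varphi,\beta\rangle .
\]
The right hand side depends only on $[S\varphi]\in E_\Phi(A,B)$. This proves injectivity.

For surjectivity, let $\zeta\colon SA\asy SB$ be equivariant and put $\kappa=(\alpha\otimes\id_B)\circ S\zeta\in\mathcal M(S^2)$. A cyclic permutation of the coordinates of $\R^3$ lies in $SO(3)$, so $\id_S\otimes\alpha$ and $\alpha\otimes\id_S$ are homotopic as asymptotic morphisms $S^3\asy S\otimes\K$. Omitting factors $\K$, we obtain equivariant homotopies
\[
S\kappa\simeq(\alpha\otimes\id_{SB})\circ(\id_{S^2}\otimes\zeta)\simeq\zeta\circ(\alpha\otimes\id_{SA})\simeq\zeta\circ(S\alpha\otimes\id_A).
\]
Since $S\alpha\circ\beta$ is the identity of $E(\C,\C)$, property (c) shows that $[S\langle\kappa,\beta\rangle]=[\zeta]$.
\end{proof}

\subsection{$\JS$-stable coefficients}
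The passage from $\Oi$ to $\JS$ reduces to a statement about the single $C^*$-algebra
\[
P=\{f\in C([0,1],\Oi):f(0),f(1)\in\C1\}
\]
and its two characters $\ev_0,\ev_1$. Connectivity will provide homotopies with values in $\K$. We move them into $\JS$ by letting only a small part of $\JS$ run through the homotopy at any given time.

Fix $\ell\in\JS$ with Lebesgue spectral measure on $[0,1]$, as in (F5). Write $\her(d)$ for the hereditary subalgebra generated by a positive element $d$, and $\dim(d)=\lim_n\tau(d^{1/n})$. Strict comparison has the following consequence.
\begin{itemize}
\item[$(*)$] If $g\colon\R\to[0,1]$ is continuous and supported in a closed interval of length less than $\dim(d)$, then $g(\ell)=v^*v$ for some $v\in\overline{d\JS}$.
\end{itemize}
Indeed, choose $g'\ge0$ which equals $2$ on that interval and satisfies $\dim(g'(\ell))<\dim(d)$. Then $(g'(\ell)-1)_+=w^*w$ with $w\in\overline{d\JS}$, and we may take $v=wg(\ell)^{1/2}$.

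Let
\[
T=\{f\in C([0,1],\K):f(0)=0,\ f(1)\in\C e_{11}\},
\]
and define the character $\chi$ by $f(1)=\chi(f)e_{11}$. A stable null-homotopy of $\varphi\colon A\asy B$ is the same as an asymptotic morphism $H\colon A\asy B\otimes T$ with $(\id\otimes\chi)\circ H=\varphi$.

\begin{lemma}\label{lem:window}
Let $d\in\JS$ be positive and nonzero. There is a homotopy $\rho^s\colon T\asy M_2(\JS)$, $s\in[0,2]$, from $\rho^0=0$ to $\rho^2=\chi\cdot(1\oplus0)$, such that $\rho^s_t$ takes values in $\her((s-\ell)_+\oplus d)$ and
\[
\rho^s_t(f)\,(g(\ell)\oplus0)=\chi(f)\,(g(\ell)\oplus0)
\]
whenever the continuous function $g$ vanishes on $[s-\frac1{t+1},\infty)$.
\end{lemma}

\begin{proof}
Choose pairwise orthogonal nonzero positive elements $d_{j,0},d_{j,1}\in\her(d)$, $j\ge2$. Fix $j$ and choose $\delta_j>0$ with $5\delta_j<\dim(d_{j,i})$ for $i=0,1$. By $(*)$ there are contractions $v_m\in\overline{d_{j,m\bmod2}\JS}$, $m\in\mathbb Z$, such that $v_m^*v_m=g_m(\ell)$ with $g_m=1$ on $[m\delta_j,(m+3)\delta_j]$. Let $(\lambda_m)$ be a partition of unity on $\R$ with $\lambda_m$ supported in $[(m+1)\delta_j,(m+3)\delta_j]$. Define columns over $\JS$ by
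\[
w_1(s)=\begin{pmatrix}1\\0\end{pmatrix},\qquad
w_j(s)=\begin{pmatrix}0\\ \sum_m\lambda_m(s)^{1/2}v_m\end{pmatrix}\quad(j\ge2).
\]
At most two consecutive terms of the sum are nonzero, so $w_j(s)^*w_j(s)=\sum_m\lambda_m(s)g_m(\ell)$. This acts as a unit on the functions of $\ell$ supported in $[s-\delta_j,s]$. The $w_j(s)$ are contractions, they depend continuously on $s$, and $w_i(s)^*w_j(s)=0$ for $i\ne j$.

Extend each $f\in T$ to $\R$ by constants, and let $f_{ij}$ be its matrix entries. The formula
\[
\rho^s_t(f)=\sum_{i,j\ge1}w_i(s)\,f_{ij}\bigl((t+1)(s-\ell)\bigr)\,w_j(s)^*
\]
defines cpc maps which are point-norm continuous in $(s,t)$. If $(i,j)\ne(1,1)$, the middle factor is a function of $\ell$ supported in $[s-\frac1{t+1},s]$. Hence $\rho^s_t$ is multiplicative on the $M_k$-valued elements of $T$ as soon as $\frac1{t+1}\le\min\{\delta_2,\dots,\delta_k\}$. As $k$ varies these elements are dense in $T$, so $\rho$ is an asymptotic morphism into $C([0,2],M_2(\JS))$. The remaining properties can be read off from the formula.
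\end{proof}

\begin{proposition}\label{prop:P}
The maps $\ev_0\cdot1_\JS$ and $\ev_1\cdot1_\JS$ define the same element of $[[P,\JS]]$.
\end{proposition}

\begin{proof}
The ideal $P_i=\ker\ev_i$ is the mapping cone of the KK-equivalence $\C\to\Oi$. It is nuclear, KK-contractible and contained in a cone. By (F4),
\begin{equation}\label{eq:contractible}
[[P_i,C\otimes\K]]=0\qquad\text{for all }C .
\end{equation}

In particular there is $H\colon P_1\asy T$ with $\chi\circ H=\ev_0|_{P_1}$. Apply Lemma~\ref{lem:window} with $d=(\ell-\frac23)_+$, and restrict to $s\in[0,\frac13]$. The values of $\rho^s$ then lie in $\her((\frac13-\ell)_+\oplus d)$. Since $(\frac13-\ell)_+$ and $d$ are orthogonal, the sum of the four matrix entries is a $*$-homomorphism from this algebra to $\JS$. Composing it with $\rho^{1/3}\circ H$, we obtain a null-homotopic $\psi\colon P_1\asy\JS$. Let $g\colon[0,1]\to[0,1]$ be continuous, with $g=1$ on $[0,\frac16]$ and $g=0$ on $[\frac14,1]$. Then $\psi(f)g(\ell)=\ev_0(f)g(\ell)$. The unital extension $\psi^+\colon P\asy\JS$ of $\psi$ is thus homotopic to $\ev_1\cdot1$, and it satisfies
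\[
\psi^+(f)g(\ell)=\ev_0(f)g(\ell)\qquad(f\in P).
\]

It follows that $\psi'=\psi^+|_{P_0}$ is an asymptotic morphism into $C=\her(1-g(\ell))$. This algebra is orthogonal to $d'=(\frac16-\ell)_+\ne0$. Apply $(*)$ to $1\otimes\ell$ and $d'\otimes1$ in $\JS\otimes\JS\cong\JS$. We find a nonzero positive $d''\in\JS$ and $v\in\overline{(d'\otimes1)(\JS\otimes\JS)}$ with $v^*v(1\otimes d'')=1\otimes d''$. Since $(C\otimes\JS)v=0$, the map
\[
\mu\colon C\otimes\her(1\oplus d'')\to\JS\otimes\JS,\qquad\mu(z)=(1,v)\,z\,(1,v)^*,
\]
is a $*$-homomorphism. By \eqref{eq:contractible} there is $H'\colon P_0\asy C\otimes T$ with $(\id\otimes\chi)\circ H'=\psi'$. Apply Lemma~\ref{lem:window} with $d''$ in place of $d$. Then $\mu\circ(\id_C\otimes\rho^s)\circ H'$, $s\in[0,2]$, is a null-homotopy of $\psi'\otimes1$ in $\JS\otimes\JS$. Its unital extension joins $\ev_0\cdot1$ to $\psi^+\otimes1$, which is homotopic to $\ev_1\cdot1$. As $\JS\otimes\JS\cong\JS$, the proof is complete.
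\end{proof}

\begin{theorem}\label{thm:Z}
Let $A$ and $B$ be separable $C^*$-algebras.
\begin{enumerate}[(i)]
\item If $\varphi_0,\varphi_1\colon A\asy B$ satisfy $[[\varphi_0\otimes1]]=[[\varphi_1\otimes1]]$ in $[[A,B\otimes\Oi]]$, then the same equality holds in $[[A,B\otimes\JS]]$.
\item If $A$ is nuclear and $B$ is stable and $\JS$-stable, then the map $\inv$ of \eqref{eq:inv} is injective.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) A homotopy from $\varphi_0\otimes1_{\Oi}$ to $\varphi_1\otimes1_{\Oi}$ is an asymptotic morphism $H\colon A\asy B\otimes P$ with $(\id_B\otimes\ev_i)\circ H=\varphi_i$. Tensor the homotopy of Proposition~\ref{prop:P} with $\id_B$ and compose it with $H$.

(ii) If $\varphi_0$ and $\varphi_1$ have the same invariant, then so do $\varphi_0\otimes1_{\Oi}$ and $\varphi_1\otimes1_{\Oi}$. These are homotopic by Theorem~\ref{thm:Oinf}. Now apply (i) and (F1).
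\end{proof}

\section{Applications to KK-theory and shape}

\subsection{KK-theory and deformations}

\begin{corollary}\label{cor:simple}
Let $A$ be a separable nuclear $C^*$-algebra with $\LL(A)\subset\{0,A\}$. This holds, for example, if $A$ is simple or if $\Prim(A)$ is Hausdorff and connected. Let $B$ be separable and $\JS$-stable, and let $\varphi,\psi\colon A\to B$ be $*$-homomorphisms, each of whose ranges generates $B$ as an ideal. Then $[[\varphi]]=[[\psi]]$ in $[[A,B\otimes\K]]$ if and only if $[\varphi]=[\psi]$ in $KK(A,B)$.
\end{corollary}

\begin{proof}
The two maps have the same type $\Phi$, and $\Phi$-equivariance is an empty condition. So $E_\Phi(A,B)=E(A,B)\cong KK(A,B)$, and Theorem~\ref{thm:Z} applies.
\end{proof}

\begin{corollary}\label{cor:deformations}
Let $A$ be a separable nuclear $C^*$-algebra. Then
\[
[[A,\Oi\otimes\K]]\cong\coprod_JK^0(A/J),
\]
where $J$ runs through the ideals of $A$ that are generated by compact ideals. Two asymptotic morphisms $A\asy\K$ become homotopic after tensoring with $1_\JS$ if and only if they vanish on the same compact ideals and have the same class in $K^0(A/J)$, where $J$ is generated by these ideals.
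\end{corollary}

\begin{proof}
The possible types are the points $x\in X$. An asymptotic morphism or homotopy is $x$-equivariant exactly if it vanishes on $J_x$. Since $\C\to\JS$ and $\C\to\Oi$ are KK-equivalences, the groups $E_x$ in question are all isomorphic to $K^0(A/J_x)$. Now use Theorems~\ref{thm:Oinf} and~\ref{thm:Z}.
\end{proof}

This applies to $A=I(G)$ for every countable amenable group $G$. The group $K^0(I(G))$ is the component $J=0$. By \cite{Ga1}, there are further components precisely when $G$ is not connective.

\subsection{Shape classification}
An element of $E_\Phi(A,B)$ determines elements of $E(A,B)$ and of $E(I,\Phi(I))$ for all $I\in\LL(A)$. For nuclear $A$ these are KK-classes.

\begin{theorem}\label{thm:shape}
Let $A$ and $B$ be separable, nuclear, stable and $\Oi$-stable. Then $A$ and $B$ are shape equivalent if and only if there are an isomorphism $\Phi\colon\LL(A)\to\LL(B)$ and an element $\zeta\in E_\Phi(A,B)$ which is invertible in $KK(A,B)$ and in $KK(I,\Phi(I))$ for all $I\in\LL(A)$. An asymptotic morphism $A\asy B$ is invertible in the asymptotic homotopy category if and only if its invariant is such a pair.
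\end{theorem}

\begin{proof}
By \cite{Da}, shape equivalence is the same as isomorphism in the asymptotic homotopy category. By Theorem~\ref{thm:Oinf} every pair $(\Phi,\zeta)$ is an invariant, so it suffices to prove the last assertion. Necessity follows from the functoriality of $\inv$.

Suppose that $\inv(\varphi)=(\Phi,\zeta)$ is as stated, and view $\zeta$ as an element of $E_0(X';A,B)$. Call an open set $U\subset X'$ \emph{good} if $\zeta$ is invertible in $E(A(U),B(U))$. The sets $X'$ and $U_I$ are good, and $U_I\cup U_{I'}=U_{I+I'}$. By the Mayer--Vietoris sequence, if three of the sets $U$, $V$, $U\cap V$, $U\cup V$ are good, then so is the fourth. The identity
\[
(U_{I_1}\cap\dots\cap U_{I_{n-1}})\cup U_{I_n}=U_{I_1+I_n}\cap\dots\cap U_{I_{n-1}+I_n}
\]
shows by induction that all finite intersections of the sets $U_I$ are good. A second induction shows that finite unions of these intersections are good. By the Milnor sequence, unions of increasing sequences of good sets are good. Thus all open sets are good.

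By \cite[Thm.~3.10]{DM}, an element of $E_0(X';A,B)$ that is invertible on every open set is invertible. Its inverse lies in $E_0(X';B,A)=E_{\Phi^{-1}}(B,A)$. Theorem~\ref{thm:Oinf} gives $\psi\colon B\asy A$ with $\inv(\psi)=(\Phi^{-1},\zeta^{-1})$. Both compositions of $\varphi$ and $\psi$ have the invariant of the identity, so they are homotopic to the identity by the same theorem.
\end{proof}

Let $V(\cdot)$ denote the Murray--von Neumann monoid.

\begin{corollary}\label{cor:whitehead}
Let $A$ and $B$ be as in Theorem~\ref{thm:shape}, and suppose that they and their compact ideals satisfy the UCT. Then $\varphi\colon A\asy B$ is invertible in the asymptotic homotopy category if and only if it induces isomorphisms
\[
K_*(A)\to K_*(B)\qquad\text{and}\qquad V(C(\T)\otimes A)\to V(C(\T)\otimes B).
\]
\end{corollary}

\begin{proof}
The compact ideals of $C(\T)\otimes A$ are the ideals $C(\T)\otimes I$ with $I\in\LL(A)$. Theorem~\ref{thm:Oinf} with source $\C$ gives a natural isomorphism
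\[
V(C(\T)\otimes A)=[[\C,C(\T)\otimes A]]\cong\coprod_{I\in\LL(A)}K_0(I)\oplus K_1(I).
\]
The components are the maximal subgroups of this monoid. So the second map is an isomorphism exactly if $\varphi_*$ and all the maps $K_*(I)\to K_*(\varphi_*(I))$ are bijective. Now use the UCT and Theorem~\ref{thm:shape}.
\end{proof}

\begin{theorem}\label{thm:semilattices}
The functor $\LL$ is an equivalence from the asymptotic homotopy category of separable, nuclear, stable, $\Ot$-stable $C^*$-algebras to the category of countable semilattices. In particular, two such algebras are shape equivalent if and only if their semilattices of compact ideals are isomorphic.
\end{theorem}

\begin{proof}
The functor is fully faithful by Theorem~\ref{thm:O2}. Let $L$ be a countable semilattice and put $Y=\Hom(L,\{0,1\})$. Let $A$ be the subhomogeneous algebra of all pairs $(g,f)\in C(Y)\oplus C(Y\times Y\times[0,1],M_2)$ such that
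\[
g(0)=0,\qquad f(x,x',0)=g(x)\oplus g(x'),\qquad f(x,x',1)=g(x\vee x')1_2 .
\]
Its irreducible representations are the evaluations of $g$ at $x\ne0$ and of $f$ at the points with $0<s<1$. For $l\in L$, let $a_l=(g,f)$ be the element with $g(x)=x(l)$ and $f$ affine in $s$. Then $\|f(x,x',s)\|=(x\vee x')(l)$. So $a_l$ has norm $0$ or $1$ in each irreducible representation and generates a compact ideal $I_l$. The map $l\mapsto I_l$ is an injective homomorphism.

Conversely, let $(g,f)$ be a test element for a compact ideal $I$. The functions $g$ and $\|f\|$ take values in $\{0,1\}$, so $\|f\|$ does not depend on $s$. Hence $g\colon Y\to\{0,1\}$ is a continuous homomorphism, and it determines $I$. Let $x_0$ be the largest element of the compact semilattice $g^{-1}(0)$. Then $g^{-1}(1)$ is the directed union of the open sets $\{x:x(l)=1\}$ with $x_0(l)=0$. By compactness it is one of them, so $I=I_l$ for some $l$. Therefore $\LL(A\otimes\Ot\otimes\K)=\LL(A)\cong L$.
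\end{proof}

\subsection{A remark on the hypotheses}
Some regularity of $B$ is needed in Theorem~\ref{thm:Z}(ii). Two stably isomorphic but non-isomorphic vector bundles over a connected finite complex $Y$ give distinct elements of $[[\C,C(Y)\otimes\K]]$ with the same invariant.

Nuclearity of $A$ cannot be weakened to exactness, as an argument in the spirit of Skandalis \cite{Sk} shows. The algebra $A=C^*_r(SL_3(\mathbb Z))$ is simple and exact. Let $\iota\colon A\to\Ot$ be a unital embedding \cite{KP}. The unital maps $a\mapsto a\otimes1$ and $a\mapsto1\otimes\iota(a)$ from $A$ to $A\otimes\Ot$ have the same invariant. Let $p\in A\otimes_{\max}A$ be the image of the Kazhdan projection under $g\mapsto\lambda_g\otimes\lambda_g$. It is nonzero, because the conjugation representation has an invariant vector, and it vanishes in $A\otimes_{\min}A$. After taking the maximal tensor product with $\id_A$, the first map sends $p$ to a nonzero projection and the second sends it to $0$. Hence the two maps are not stably homotopic as asymptotic morphisms.

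\end{document}
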